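\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\FG}{\mathcal{FG}}
\newcommand{\DD}{\mathbf D}
\newcommand{\PP}{\mathbf P}
\newcommand{\TT}{\mathbf T}
\newcommand{\Mh}{\widehat M}
\newcommand{\op}[1]{\operatorname{#1}}

\title[The homeomorphism problem for non-orientable three-manifolds]{The homeomorphism problem for\\ non-orientable three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two compact $3$-manifolds are homeomorphic, with no assumption on orientability or on the boundary. After cutting along spheres, disks and two-sided projective planes, we attach to each non-exceptional piece a diagram of groups, prove that it is a complete invariant, and show that two such diagrams can be compared effectively. As a consequence, we solve the isomorphism problem for the fundamental groups of all closed $3$-manifolds.
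\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Closed manifolds of dimension at least four cannot be classified by an algorithm \cite{Mar58}, but orientable $3$-manifolds can. For Haken manifolds this is the outcome of work of Haken, Waldhausen, Johannson, Hemion and Matveev \cite{Mat07}, and the general orientable case rests on geometrization \cite{SS14}, \cite{Kup19}. Orientability is a standing hypothesis in these solutions. To our knowledge, the homeomorphism problem for non-orientable $3$-manifolds, even closed ones, has remained open; for the state of the subject see \cite{AFW15}, \cite{Lac20}, \cite{FHK26}. The conjugacy problem in their fundamental groups was solved by Pr\'eaux \cite{Pre16}.

One cannot simply pass to the orientation double cover, for one must then decide whether two involutions are conjugate. Moreover, an irreducible non-orientable manifold may contain two-sided projective planes. The pieces between these planes are not aspherical, and their homeomorphism types and adjacencies do not determine the manifold (Section \ref{sec:examples}). Our main result removes the orientability hypothesis.

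\begin{theorem}\label{thm:main}
There is an algorithm which, given triangulations of two compact $3$-manifolds, decides whether they are homeomorphic.
\end{theorem}

\begin{corollary}\label{cor:iso}
There is an algorithm which, given finite presentations of two groups known to be fundamental groups of closed $3$-manifolds, orientable or not, decides whether they are isomorphic.
\end{corollary}

The method comes from Bellettini, Paolini and Wang \cite{BPW19}. They encode a closed surface in $S^3$ by the diagram of fundamental groups of its components and complementary regions. The homomorphisms are taken modulo conjugation, and the orientations of the surfaces are recorded separately. To prove that this invariant is complete, they split along spheres, realize the group isomorphisms one region at a time, and glue. We carry out this scheme for canonical surfaces in an arbitrary $3$-manifold, and then make it effective.

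Call a compact connected $3$-manifold $M$ \emph{simple} if it is irreducible and $\partial$-irreducible, it is not a ball, and every two-sided projective plane in it is parallel to a boundary component. Essential tori and annuli are allowed. Call a simple manifold \emph{exceptional} if it is closed and orientable, a closed Sol manifold, or $P^2\times I$.

Let $M$ be simple and non-exceptional. Coning off the projective planes in $\partial M$ and turning the rest of $\partial M$ into mirrors produces an orbifold. Its fundamental group $E$ carries a natural homomorphism $\omega\colon E\to(\Z/2)^2$, and we call an isomorphism \emph{admissible} if it commutes with $\omega$. The torus decomposition of the cover given by $\ker\omega$ cuts $M$ into pieces $M_v$ along surfaces $\Sigma_e$. Their orbifold groups form spans
\begin{equation}\label{eq:span}
G_v\longleftarrow G_e\longrightarrow G_w ,
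\end{equation}
which make up the \emph{fundamental graph} $\FG(M)$. The role of the intersection forms of \cite{BPW19} is played by the finite set $\beta(M)$, whose elements are the non-orientable components of $\partial M$ and the orientations of the orientable ones. Precise definitions are in Section \ref{sec:graph}.

\begin{theorem}\label{thm:complete}
Let $M,M'$ be simple and non-exceptional.
\begin{enumerate}
\item[(i)] Every admissible isomorphism $E\to E'$ is induced by a homeomorphism $M\to M'$.
\item[(ii)] A bijection $b\colon\beta(M)\to\beta(M')$ is induced by a homeomorphism $M\to M'$ if and only if some equivalence $\FG(M)\to\FG(M')$ is compatible with $b$.
\end{enumerate}
\end{theorem}

Part (i) is a statement of Waldhausen type \cite{Wal68}. Results of this kind were obtained by Heil \cite{Hei69} and Swarup \cite{Swa73} for non-orientable manifolds, and by Zimmermann \cite{Zim86} and Takeuchi \cite{Tak91} for group actions and orbifolds. We need it without a Haken hypothesis, and derive it from theorems of Meeks--Scott \cite{MS86} and Dinkelbach--Leeb \cite{DL09}. Part (ii) leads to the following result, on which Theorem \ref{thm:main} rests.

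\begin{theorem}\label{thm:compute}
Given simple manifolds $M,M'$, one can list all the bijections $\beta(M)\to\beta(M')$ that are induced by homeomorphisms $M\to M'$.
\end{theorem}

Comparing graphs of groups one vertex at a time is familiar from \cite{DG08}, \cite{DG11}, and mapping class groups of orientable manifolds with boundary are computed in \cite{Bar25}. Our algorithm uses unbounded searches, and we make no claim about its running time.

Section \ref{sec:preli} collects conventions and quoted results. Section \ref{sec:decomp} cuts a manifold into simple ones. Theorems \ref{thm:complete} and \ref{thm:compute} are proved in Sections \ref{sec:graph} and \ref{sec:compare}, and Theorem \ref{thm:main} and its corollary in Section \ref{sec:proof}. Section \ref{sec:examples} contains two examples.

\section{Preliminaries}\label{sec:preli}

Apart from universal covers, manifolds are compact, and they are connected unless they arise by cutting. We pass freely between the topological, piecewise linear and smooth categories, as one may in dimension three. Group actions are smooth. A manifold is irreducible if every embedded sphere bounds a ball; it may still contain two-sided projective planes. Bold letters denote finite systems of disjoint surfaces.

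Manifolds are given by triangulations, groups by finite presentations, and homomorphisms by the images of generators. Subdivisions, simplicial surfaces, piecewise linear homeomorphisms and group isomorphisms can all be enumerated. So an object of this kind with a verifiable property can be found \emph{by search} once it is known to exist.

\begin{definition}[\textbf{Boundary data}]
For a compact surface $S$, let $\beta(S)$ be the set of components of its orientation double cover. For a $3$-manifold put $\beta(M)=\beta(\partial M)$, and let $\BB(M,M')$ be the set of bijections $\beta(M)\to\beta(M')$ induced by homeomorphisms $M\to M'$.
\end{definition}

Thus $\BB(M,M')\neq\emptyset$ exactly when $M\cong M'$. This includes the closed case, where the only candidate is the empty bijection.

\subsection{Known algorithms}
\begin{enumerate}
\item[(A1)] For orientable $3$-manifolds, one can decide irreducibility, $\partial$-irreducibility and incompressibility of a two-sided surface, and recognize $B^3$ and $S^3$ \cite{Mat07}. One can decide whether two closed oriented $3$-manifolds admit an orientation-preserving homeomorphism \cite{Kup19}.
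\item[(A2)] For an orientable irreducible $3$-manifold whose boundary is empty or a union of incompressible tori, one can compute the JSJ decomposition, the geometries and the Seifert fibrations \cite{JT95}, \cite{SS14}, \cite{Kup19}.
\item[(A3)] For two orientable $3$-manifolds with hyperbolic interiors of finite volume, one can list the isometries between them. Equivalently, one can list without repetition the conjugacy classes of isomorphisms between their fundamental groups \cite{Kup19}; see also \cite{Wee93}, \cite{DG08}.
\item[(A4)] Let $B,B'$ be word hyperbolic groups, possibly with torsion, with finite tuples of elements $S_1,\dots,S_k$ and $S_1',\dots,S_k'$. One can decide whether some isomorphism $B\to B'$ sends each $S_i$ to a conjugate of $S_i'$. One can compute generators of the group of automorphisms of $B$ sending each $S_i$ to a conjugate of itself \cite{DG11}.
\item[(A5)] The isomorphism problem for virtually polycyclic groups is solvable \cite{Seg90}.
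\end{enumerate}

\subsection{Finite group actions}
Let a finite group act on an orientable irreducible $3$-manifold $W$ with infinite fundamental group. The hyperbolic case of (G1) is proved in \cite{DL09}, and everything else in \cite[Sections 2 and 8]{MS86}.
\begin{enumerate}
\item[(G1)] If $W$ is closed and has a Euclidean, Nil, Sol or hyperbolic metric, then it has an invariant one.
\item[(G2)] If $W$ is Seifert fibered and the action preserves the subgroup generated by a regular fiber, then there is an invariant Seifert fibration with the same fiber subgroup.
\item[(G3)] If $W=T^2\times I$, then the action is conjugate to a product action.
\item[(G4)] If $W$ is closed and not geometric, then its JSJ tori can be chosen invariant.
\end{enumerate}
We also use Smith's theorem that the fixed set of an involution of a contractible manifold is $\Z/2$-acyclic, and in particular non-empty and connected.

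\subsection{Two algebraic lemmas}

\begin{lemma}\label{lem:cosets}
Let $A$ be a group of automorphisms given by finitely many generators, and $A_1$ a subgroup of finite index with decidable membership. Then one can compute coset representatives and generators for $A_1$.
\end{lemma}
\begin{proof}
The membership test lets us construct the finite Schreier graph, starting from the trivial coset. Both are read off from a spanning tree.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $G,G'$ be finitely presented groups with free abelian normal subgroups $L,L'$, given by finite bases, and let $\lambda\colon L\to L'$ be an isomorphism.
\begin{enumerate}
\item[(i)] Given an isomorphism $\psi\colon G/L\to G'/L'$, one can decide whether some isomorphism $G\to G'$ induces $\lambda$ and $\psi$. One can compute generators of the group of automorphisms of $G$ inducing the identity on $L$ and on $G/L$.
\item[(ii)] If $G/L$ and $G'/L'$ are finite, then the isomorphisms $G\to G'$ extending $\lambda$ fall into finitely many classes under conjugation by $L'$, and one can list representatives.
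\end{enumerate}
\end{lemma}
\begin{proof}
Present $G$ on the basis of $L$ and further generators $x_j$, and let $y_j\in G'$ represent $\psi(x_jL)$. An isomorphism inducing $\lambda,\psi$ sends $x_j$ to $\ell_jy_j$ for some $\ell_j\in L'$. Under this substitution each relator becomes an element of $L'$ that depends affinely on $(\ell_j)$, with coefficients that can be found by search. Every solution of the resulting integer linear system defines an isomorphism, by the five lemma. When $\lambda,\psi$ are identities and $y_j=x_j$, composition corresponds to addition of solutions. This proves (i).

In (ii) there are finitely many $\psi$. For each, the solution set is empty or a coset of the lattice of cocycles $Z^1(G'/L';L')$, and conjugation by $L'$ acts by adding coboundaries. The quotient $H^1(G'/L';L')$ is finite.
\end{proof}

\section{Decomposition into simple manifolds}\label{sec:decomp}

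\subsection{Projective planes}

\begin{definition}[\textbf{Capped cover}]
If $M$ is orientable, put $\Mh=M$. Otherwise, let $\Mh$ be the orientation double cover with a ball, called a cap, attached to each sphere that covers a projective plane of $\partial M$. The deck involution extends antipodally over the caps to an involution $\iota$ of $\Mh$, whose fixed points are the centers of the caps.
\end{definition}

\begin{lemma}\label{lem:simple}
$M$ is simple if and only if $\Mh$ is irreducible, $\partial$-irreducible and not a ball. In that case $\Mh$ is aspherical, unless $M$ is closed and orientable or $M\cong P^2\times I$.
\end{lemma}
\begin{proof}
An orientable manifold contains no two-sided projective plane, so for orientable $M$ only the sphere theorem is needed. Let $M$ be non-orientable. By the loop theorem, $M$ is $\partial$-irreducible if and only if $\Mh$ is.

Suppose $M$ is simple, and let $K\subset\pi_2(M)$ be the submodule generated by the projective planes in $\partial M$. If $K\ne\pi_2(M)$, the projective plane theorem \cite{Eps61}, \cite[Theorem 4.12]{Hem76} gives an embedded sphere or two-sided projective plane whose class is not in $K$, contrary to simplicity. So $\pi_2(\Mh)=\pi_2(M)/K=0$, and $\Mh$ is irreducible by the Poincar\'e conjecture. It has no boundary sphere.

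Conversely, suppose $\Mh$ is irreducible. A sphere in $M$ lifts to the boundary of a ball $C\subset\Mh$. As $\iota$ is an involution, $C$ and $\iota C$ are not nested. If they cover $\Mh$, then $\Mh=S^3$, and we replace $C$ by the complementary ball. So we may assume they are disjoint. Then $C$ contains no cap and embeds in $M$. Hence $M$ is irreducible.

A two-sided projective plane in $M$ lifts to an invariant sphere whose sides are preserved, so any ball it bounds is invariant. By Smith's theorem this ball contains exactly one cap. By Livesay's theorem \cite{Liv63} the rest of the ball covers a copy of $P^2\times I$. Hence $M$ is simple.

Finally, $\Mh$ is aspherical if its fundamental group is infinite. If it is finite, then $\pi_1(M)=\Z/2$ and $\partial M$ consists of two projective planes \cite{Eps61}. So $\Mh=S^3$, and $M\cong P^2\times I$ by Livesay's theorem again.
\end{proof}

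By (A1), we can therefore recognize simple manifolds and $P^2\times I$. The proof also shows that every two-sided projective plane in $P^2\times I$ cuts it into two products. Recall that every self-homeomorphism of $P^2$ is isotopic to the identity. The next statement goes back to Negami \cite{Neg81}.

\begin{proposition}[\textbf{Canonical projective planes}]\label{prop:planes}
Let $M$ be irreducible and $\partial$-irreducible, and not $B^3$, $P^2\times I$ or $P^2\times S^1$. Up to isotopy, there is a unique system $\PP$ of two-sided projective planes that cuts $M$ into simple manifolds other than $P^2\times I$.
\end{proposition}
\begin{proof}
\textbf{Existence:} By Kneser--Haken finiteness, there is a maximal system of two-sided projective planes that are parallel neither to each other nor to the boundary. A ball contains no projective plane, so the pieces are irreducible. They are simple by maximality, and none is a product.

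\textbf{Uniqueness:} Let $\PP'$ be another such system, transverse to $\PP$. Since both systems are two-sided, each curve of $\PP\cap\PP'$ is two-sided in both, and so bounds a disk in both. By irreducibility, an innermost disk argument makes the systems disjoint. Each component of $\PP'$ is now parallel to a component of $\PP\cup\partial M$. None is parallel to $\partial M$, and no two are parallel to the same component of $\PP$, since otherwise $\PP'$ would cut off a product. Thus $\PP'$ is isotopic to a subsystem of $\PP$, and by symmetry to all of it.
\end{proof}

\subsection{Disks}
Let $M$ be irreducible. A system $\DD$ of properly embedded disks is \emph{complete} if it cuts $M$ into $\partial$-irreducible manifolds, balls included. One obtains such a system by compressing the boundary as long as possible.

\begin{definition}[\textbf{Core}]
The core $M_\DD$ is the union of the components of $M$ cut along a complete system $\DD$ that are not balls. Each component $S$ of $\partial M_\DD$ comes from a unique component $p(S)$ of $\partial M$, and an orientation of $p(S)$ induces one of $S$. This defines a map $p\colon\beta(M_\DD)\to\beta(M)$. A homeomorphism $g\colon M_\DD\to M'_{\DD'}$ lies over $b\colon\beta(M)\to\beta(M')$ if $p'\circ\beta(g)=b\circ p$.
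\end{definition}

The following is the form of the uniqueness of characteristic compression bodies \cite{Bon83} that we need. Its first half imitates the usual proof of uniqueness of the prime decomposition.

\begin{proposition}\label{prop:disks}
Let $M,M'$ be irreducible, with complete systems $\DD,\DD'$. A bijection $b\colon\beta(M)\to\beta(M')$ belongs to $\BB(M,M')$ if and only if it is induced by a homeomorphism $\partial M\to\partial M'$ and some homeomorphism $g\colon M_\DD\to M'_{\DD'}$ lies over it.
\end{proposition}
\begin{proof}
\textbf{Necessity:} It suffices to show that the cores of two complete systems $\DD,\DD^*$ in $M$ are homeomorphic over the identity. A disk disjoint from a complete system cuts a ball off the piece containing it. Adding it to the system therefore preserves completeness, and preserves the core up to homeomorphism over the identity. This settles the case of disjoint systems.

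In general, remove the circles of $\DD\cap\DD^*$ by an isotopy. An arc of intersection that is outermost in $\DD^*$ cuts off a half-disk. Surgery along this half-disk turns a disk $D\subset\DD$ into two disks $D_1,D_2$ disjoint from $\DD$, and $D,D_1,D_2$ cut a ball out of $M$. Add $D_1,D_2$ to $\DD$, and then delete $D$. The deletion glues that ball to another piece along a single disk, so it too preserves completeness and the core. The new system meets $\DD^*$ in fewer arcs, and we conclude by induction.

\textbf{Sufficiency:} The manifold $M$ is obtained from a copy of $M_\DD$ by attaching a compression body $C_F$ for each component $F$ of $\partial M$. Here $C_F$ is built from balls, $1$-handles, and the products $S\times I$ with $p(S)=F$, and it is attached along the surfaces $S\times 0$. After handle slides, $C_F$ is a boundary connected sum, along the surfaces $S\times1$, of these products and a possibly non-orientable handlebody $V$. The genus of $V$ is determined by $\chi(F)$ and the numbers $\chi(S)$. Let $F'$ correspond to $F$ under $b$. We must extend $g$ to a homeomorphism $C_F\to C_{F'}$ inducing $b$.

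Suppose $F$ is orientable, and orient $F,F'$ in accordance with $b$. The maps $g|_S$ preserve the induced orientations. Choose an orientation-preserving homeomorphism $V\to V'$. The homeomorphisms of the summands then fit together, by the disk theorem.

Suppose $F$ is non-orientable. If all the $S$ are orientable, then $V,V'$ are both non-orientable. Otherwise we make $V,V'$ both orientable, by sliding feet of handles around an orientation-reversing loop in some $S\times1$. Either way $V\cong V'$. Now start from a non-orientable summand and add the others one at a time. Any two embeddings of a disk in a connected non-orientable surface are isotopic, so the homeomorphism extends at each stage.
\end{proof}

\subsection{Finding the decomposition}

\begin{lemma}\label{lem:find}
Given a $3$-manifold, one can find a system of spheres such that cutting along it and capping off gives irreducible manifolds. In each of these one can find a complete disk system. For each component of the core, one can either recognize it as $P^2\times I$ or $P^2\times S^1$, or find the system of Proposition \ref{prop:planes}.
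\end{lemma}
\begin{proof}
Search simultaneously for spheres, disks in the capped pieces, and two-sided projective planes in what remains, such that all final pieces are balls or simple. Such systems exist, and the condition is decidable by Lemma \ref{lem:simple}. By innermost disk and outermost arc arguments, gluing along two-sided projective planes preserves irreducibility and $\partial$-irreducibility, and gluing along disks preserves irreducibility. So the spheres and disks are as required. Finally, while some piece is $P^2\times I$ and is adjacent to a different piece, delete a plane between them. If a product is left at the end, its component is $P^2\times I$ or $P^2\times S^1$.
\end{proof}

\section{The fundamental graph}\label{sec:graph}

\subsection{Construction}
Let $M$ be simple, and neither closed orientable nor $P^2\times I$. If $\Mh$ is closed, put $N=\Mh$. Otherwise let $N$ be the double of $\Mh$, and $\rho$ the reflection of $N$ in $\partial\Mh$. By Lemma \ref{lem:simple}, $N$ is closed, orientable, irreducible and aspherical. Let $Q\le\langle\iota\rangle\times\langle\rho\rangle=(\Z/2)^2$ be generated by those of $\iota,\rho$ that are defined. Then $N/Q$ is $M$ with its boundary projective planes coned off.

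Let $X$ be the universal cover of $N$, and $E$ the group of all lifts of elements of $Q$. Write $\omega\colon E\to Q$ for the projection and $\pi=\pi_1(N)$ for its kernel. Call a point of $X$ over the center of a cap a \emph{center}, and a component of the preimage of $\partial\Mh$ a \emph{mirror}. Each center and each mirror is fixed pointwise by a unique involution in $E$, and $E$ acts freely elsewhere. A homeomorphism $M\to M'$ lifts to $X\to X'$, and so induces an admissible isomorphism $E\to E'$, defined up to conjugation.

\begin{lemma}\label{lem:sol}
$N$ is not a Nil manifold. If $N$ is a Sol manifold, then $M$ is a closed Sol manifold.
\end{lemma}
\begin{proof}
In both cases $Q$ acts isometrically by (G1), and we use the description of the isometry groups in \cite{Sco83}. All isometries of Nil preserve orientation, whereas $\iota$ and $\rho$ reverse it.

A point stabilizer of Sol consists of the maps $(x,y,t)\mapsto(\pm x,\pm y,t)$ and $(\pm y,\pm x,-t)$. Its only orientation-reversing involutions are $(-x,y,t)$ and $(x,-y,t)$. If $E$ contained a conjugate of one of these, that element would preserve the lattice $\pi\cap\R^2$, and the coordinate axes would contain non-zero lattice vectors. This is impossible, since the axes are the eigenlines of an Anosov automorphism of the lattice. So there are no centers or mirrors.
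\end{proof}

From now on $M$ is non-exceptional. If $N$ is geometric, put $\TT=\emptyset$. Otherwise take invariant JSJ tori by (G4). Keep those that bound a twisted $I$-bundle over the Klein bottle, replace each of the others by the boundary of an invariant tubular neighborhood, and call the result $\TT$. A piece of $N$ cut along $\TT$ has one of four types:
\begin{itemize}
\item \emph{thin}: an $I$-bundle over the torus or the Klein bottle;
\item \emph{Seifert}: Seifert fibered over a hyperbolic orbifold;
\item \emph{hyperbolic}: with hyperbolic interior of finite volume;
\item \emph{Euclidean}: closed and flat.
\end{itemize}
Every torus of $\TT$ has a thin piece on exactly one side, so no element of $Q$ exchanges its sides. Hence $\TT$ misses the fixed points of $\iota$ and is transverse to $\partial\Mh$, and we may assume that it misses the caps. Its image in $M$ is a system of two-sided tori, Klein bottles, annuli and M\"obius bands $\Sigma_e$, which cut $M$ into pieces $M_v$. Let $\Lambda$ be the dual graph. By (A1) and (A2), such a system in $M$ can be found by search.

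\begin{definition}[\textbf{Fundamental graph}]
For each vertex $v$ of $\Lambda$, choose a component $X_v$ over $M_v$ of $X$ cut along the preimage of $\TT$. Let $G_v\le E$ be its stabilizer, and $\partial_v$ the $G_v$-set of its boundary planes. For each edge $e$, let $G_e$ be the stabilizer of a plane over $\Sigma_e$. Moving that plane into $\partial_v$, for an endpoint $v$ of $e$, gives the homomorphisms \eqref{eq:span}, defined up to conjugation. These data and the restrictions of $\omega$ form the fundamental graph $\FG(M)$.
\end{definition}

\begin{definition}[\textbf{Equivalence}]
A local isomorphism from $v\in\Lambda$ to $v'\in\Lambda'$ is an admissible isomorphism $\phi_v\colon G_v\to G_{v'}$ together with a $\phi_v$-equivariant bijection $\partial_v\to\partial_{v'}$. It induces a bijection $e\mapsto e'$ between the incident edges, and isomorphisms $G_e\to G_{e'}$ defined up to inner automorphisms.

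An equivalence $\FG(M)\to\FG(M')$ is an isomorphism $\Lambda\to\Lambda'$ together with a local isomorphism at each vertex. We require that these induce the given map on edges, and that the two ends of each edge $e$ induce the same isomorphism $G_e\to G_{e'}$, up to inner automorphisms.
\end{definition}

Local isomorphisms preserve the type of a vertex, since this is determined by $G_v\cap\pi$. If $v$ is thin, $\partial_v$ has two elements, with the same stabilizer. Otherwise distinct planes of $\partial_v$ have distinct stabilizers, so the bijection is determined by $\phi_v$.

\subsection{Realization}

\begin{lemma}\label{lem:faithful}
\leavevmode
\begin{enumerate}
\item[(i)] Let $(U,G)$ be $(X,E)$ or some $(X_v,G_v)$. A homeomorphism $h$ of $U$ that commutes with $G$ and preserves each boundary plane fixes each center in $U$. It also preserves the intersection of $U$ with each mirror, together with its orientations.
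\item[(ii)] A homeomorphism of a plane over $\Sigma_e$ that commutes with the stabilizer $G_e$ is isotopic to the identity through such homeomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A center, or a component $\Pi$ of the intersection of $U$ with a mirror, is a component of the fixed set in $U$ of an involution $r\in G$. By Smith's theorem it is the whole fixed set, so $h$ preserves it. If $\partial\Pi=\emptyset$, then $h|_\Pi$ covers a map of a closed orientable aspherical surface that is homotopic to the identity, so it preserves orientation. Otherwise let $\ell$ be a boundary line of $\Pi$. It is the fixed set of $r$ in a boundary plane, so $h(\ell)=\ell$. Since $h$ commutes with a translation of $\ell$, it preserves the direction of $\ell$, and hence the orientation of $\Pi$.

(ii) The homeomorphism covers a homeomorphism $u$ of $\Sigma_e$. If $\Sigma_e$ is closed, then $u$ is homotopic, and so isotopic, to the identity. Otherwise $u$ preserves each boundary circle and its direction, by the argument in (i). As $\Sigma_e$ is an annulus or a M\"obius band, $u$ is again isotopic to the identity. The lifted isotopy commutes with $G_e$ and ends at a central element of $G_e$. In an invariant flat metric, this element is the translation by a vector fixed by all linear parts of $G_e$. Shrink that vector to zero.
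\end{proof}

\begin{proposition}\label{prop:realize}
Every local isomorphism is induced by an equivariant diffeomorphism $X_v\to X_{v'}$, and hence by a homeomorphism $M_v\to M_{v'}$ taking $M_v\cap\partial M$ to $M_{v'}\cap\partial M'$.
\end{proposition}
\begin{proof}
By the uniqueness of equivariant tubular neighborhoods, an equivariant diffeomorphism can be made to preserve the lifted caps, and it then descends. So it suffices to construct one. Write $\phi\colon G\to G'$ for the isomorphism.

\textbf{Case 1. Closed Euclidean or closed hyperbolic pieces.}
By (G1), both groups act isometrically. Apply the rigidity theorem of Bieberbach or of Mostow.

\textbf{Case 2. Thin pieces.}
Let $L\cong\Z^2$ be the stabilizer in $\pi$ of a boundary plane. It is normal of finite index in $G$, and $\phi(L)=L'$. Apply (G3) to the action of $G/L$ on $X_v/L\cong T^2\times I$. We get $X_v=\R^2\times[-1,1]$, with $G$ acting by Euclidean isometries on the first factor and by signs on the second. The sign records the action on $\partial_v$, so $\phi$ preserves it.

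Identify the two copies of $\R^2$ by the linear map extending $\phi|_L$. The two actions then agree on $L$ and have the same linear parts. They differ by a cocycle of the finite group $G/L$ with values in $\R^2$, so they are conjugate by a translation. On the second factor use $\pm\op{id}$, as the bijection of boundary planes requires.

\textbf{Case 3. Seifert pieces.}
The fiber subgroup $Z=\langle z\rangle$ is the largest normal cyclic subgroup of $G\cap\pi$. So it is normal in $G$, and $\phi(Z)=Z'$. Choose an invariant fibration by (G2), and an invariant metric. Parametrize each fiber of $X_v$ proportionally to arc length, so that $z$ is the unit translation. Then $X_v=Y\times\R$, where $Y$ is the universal cover of the base orbifold, and
\[
g(y,t)=\big(gy,\ \epsilon(g)t+c_g(y)\big),\qquad\text{where } gzg^{-1}=z^{\epsilon(g)}.
\]
Do the same for $X_{v'}$, using the generator $\phi(z)$.

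The group $B=G/Z$ acts properly and cocompactly on $Y$, preserving a hyperbolic metric with geodesic boundary. The kernel of this action is the largest finite normal subgroup of $B$; let $\bar B$ be the quotient by it. Regard $Y$ as a convex subset of $\mathbb H^2$. The reflections in its boundary lines, together with $\bar B$, generate a cocompact discrete group
\[
\big(\ast_{\partial_v}\Z/2\big)\rtimes\bar B .
\]
The local isomorphism induces an isomorphism of these cocompact groups. This is realized by a homeomorphism of $\mathbb H^2$ \cite{Mac67}, which can be taken to be a diffeomorphism \cite{DE86}. It matches the boundary lines, so it takes $Y$ to $Y'$. We may thus assume $Y=Y'$ and $G=G'$.

We finish with the averaging argument of Conner and Raymond; see \cite{LR10}. The difference $d_g=c_g'-c_g$ depends only on the image of $g$ in $B$, and $d_{ag}(y)=\epsilon(a)d_g(y)+d_a(gy)$. Choose a smooth function $\kappa$ on $Y$ with compact support such that $\sum_{a\in B}\kappa(ay)=1$, and put
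\[
u(y)=-\sum_{a\in B}\kappa(ay)\,\epsilon(a)\,d_a(y).
\]
Then $u(gy)=\epsilon(g)u(y)+d_g(y)$. So $(y,t)\mapsto(y,t+u(y))$ conjugates the first action to the second.

\textbf{Case 4. Hyperbolic pieces with boundary.}
We reduce to the closed case by Dehn filling. Put $\Gamma=G\cap\pi$ and $W=X_v/\Gamma$, and let $Q_v=\omega(G)$ act on $W$. The stabilizer in $Q_v$ of a boundary torus acts on its rational homology by commuting involutions, so it preserves a slope. Choose an invariant system $s$ of slopes, one on each boundary torus, and let $s'=\phi(s)$.

In an invariant flat metric on $\partial W$, the closed geodesics of slope $s$ form an invariant circle bundle. The action extends linearly over the associated disk bundle. Hence it extends to the orbifold $W_n$ obtained by filling along $s$ and giving the cores cone order $n$. For large $n$, both $W_n$ and $W_n'$ are hyperbolic \cite[Chapter 5]{Thu79}. Let $\bar\Gamma\le\bar G$ be the quotients of $\Gamma\le G$ by the normal closure of the $n$-th powers of the slopes. They act on the universal cover $U$ of $W_n$. We observe:
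\begin{itemize}
\item[($*$)] every group of diffeomorphisms of $U$ containing $\bar\Gamma$ with finite index preserves a hyperbolic metric.
\end{itemize}
Indeed, by Selberg's lemma such a group has a torsion-free normal subgroup of finite index contained in $\bar\Gamma$, and (G1) applies to the quotient manifold.

By ($*$) and Mostow rigidity, the isomorphism $\bar G\to\bar G'$ induced by $\phi$ is realized by a $Q_v$-equivariant diffeomorphism $W_n\to W_n'$. This preserves the cores, so we may assume that it takes $W$ to $W'$. A suitable lift $X_v\to X_{v'}$ induces an admissible isomorphism $\psi\colon G\to G'$, which takes $s$ to $s'$ and agrees with $\phi$ on $\bar G$.

By Mostow--Prasad rigidity, the outer class of $\psi^{-1}\phi|_\Gamma$ is realized by a periodic diffeomorphism $k$ of $W$. It preserves $s$, so it extends as above to a periodic diffeomorphism of $W_n$. The extension induces an inner automorphism of $\bar\Gamma$, and thus has a lift to $U$ that centralizes $\bar\Gamma$. By ($*$) this lift is an isometry centralizing a lattice, so it is trivial. Hence $k=\op{id}$.

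After changing our lift by an element of $\Gamma'$, we therefore have $\psi=\phi$ on $\Gamma$. For $g\in G$, the element $\psi(g)^{-1}\phi(g)$ then centralizes $\Gamma'$, and it lies in $\Gamma'$ by admissibility. So it is trivial, and $\psi=\phi$.
\end{proof}

Put $\beta_v=\beta(M_v\cap\partial M)$. The inclusions give maps $\beta_v\to\beta(M)$, whose images cover $\beta(M)$. By Proposition \ref{prop:realize} and Lemma \ref{lem:faithful}(i), a local isomorphism determines a bijection $\beta_v\to\beta_{v'}$, in a way that respects composition. We can compute this bijection by searching for a homeomorphism that induces the local isomorphism.

\begin{definition}[\textbf{Compatibility}]
An equivalence is compatible with $b\colon\beta(M)\to\beta(M')$ if each of its bijections $\beta_v\to\beta_{v'}$ lies over $b$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
\textbf{Step 1: From an equivalence to a homeomorphism.}
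Realize each local isomorphism by Proposition \ref{prop:realize}. On each $\Sigma_e$ we get two homeomorphisms, which are isotopic by Lemma \ref{lem:faithful}(ii). After a correction in a collar of $\Sigma_e$, they glue to a homeomorphism $M\to M'$. If the equivalence is compatible with $b$, this homeomorphism induces $b$.

\textbf{Step 2: From an admissible isomorphism to a homeomorphism.}
Let $\phi\colon E\to E'$ be admissible. If $N$ is geometric, so is $N'$, and $\phi$ is a local isomorphism to which Proposition \ref{prop:realize} applies.

Otherwise let $\mathcal T,\mathcal T'$ be the trees dual to the preimages of $\TT,\TT'$. By Waldhausen's theorem and the uniqueness of the JSJ decomposition, $\phi|_\pi$ is induced by a homeomorphism $(N,\TT)\to(N',\TT')$. So there is a $\phi|_\pi$-equivariant isomorphism $\tau\colon\mathcal T\to\mathcal T'$. It is unique, because a non-thin vertex is determined by its stabilizer in $\pi$, and a thin vertex by its two neighbors. For $g\in E$, the map $\phi(g)\tau g^{-1}$ is also $\phi|_\pi$-equivariant, so it equals $\tau$. Thus $\tau$ is $\phi$-equivariant, and the restrictions of $(\phi,\tau)$ to the vertices form an equivalence $\Phi\colon\FG(M)\to\FG(M')$.

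Realize these restrictions on the pieces $X_v$, and extend to their translates by $\phi$-equivariance. On each plane over $\TT$, the maps from the two sides differ by a homeomorphism commuting with the stabilizer. Correct this in invariant collars, using Lemma \ref{lem:faithful}(ii). The result is a $\phi$-equivariant homeomorphism $h_0\colon X\to X'$ that respects pieces and caps. It descends to a homeomorphism $f_0\colon M\to M'$, which proves (i). By construction, $\Phi$ is compatible with $\beta(f_0)$.

\textbf{Step 3: From a homeomorphism to an equivalence.}
Lift $f\colon M\to M'$ to $h\colon X\to X'$, and apply Step 2 to the isomorphism that $h$ induces. Then $h^{-1}h_0$ commutes with $E$, so $\beta(f)=\beta(f_0)$ by Lemma \ref{lem:faithful}(i). Hence $\Phi$ is compatible with $\beta(f)$.
\end{proof}

\section{Comparison of fundamental graphs}\label{sec:compare}

Only at a Seifert vertex will we have to deal with infinitely many local isomorphisms, and we treat this case first.

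\begin{proposition}\label{prop:seifert}
Let $v,v'$ be Seifert vertices. Given a bijection $e\mapsto e'$ between their incident edges, isomorphisms $G_e\to G_{e'}$ up to inner automorphisms, and a bijection $\beta_v\to\beta_{v'}$, one can decide whether some local isomorphism induces these data.
\end{proposition}
\begin{proof}
Write $G=G_v$, let $Z$ be the fiber subgroup, and put $B=G/Z$. This group is virtually free or virtually a closed hyperbolic surface group, so it is word hyperbolic. For each incident edge, regard $G_e$ as a subgroup of $G$ and put $L_e=G_e\cap\pi\cong\Z^2$. Then $L_e/Z$ is an infinite cyclic normal subgroup of finite index in $G_e/Z$.

\textbf{Step 1: Isomorphisms of the bases.}
Let $\mathcal I(B,B')$ be the set of isomorphisms $B\to B'$ that take each pair $(G_e/Z,L_e/Z)$ to a conjugate of $(G_{e'}/Z',L_{e'}/Z')$. By Lemma \ref{lem:lift}(ii), we can list the finitely many isomorphisms between two such pairs, up to conjugation. Fix a generating tuple of each $G_e/Z$. Then $\mathcal I(B,B')$ is an explicit finite union of sets of the kind considered in (A4). So we can decide whether it is empty, in which case the answer is no, and otherwise find an element $\psi_0$. We can also compute generators of the group $\mathcal I(B,B)$: take those given by (A4), and one element from each non-empty set of the corresponding union.

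\textbf{Step 2: Lifting.}
Let $A_1\le\mathcal I(B,B)$ consist of the automorphisms that lift to $G$. Membership in $A_1$ is decidable, by Lemma \ref{lem:lift}(i) with $\lambda=\pm1$.

We claim that $A_1$ has finite index. The extension $G$ is determined by a character $\epsilon\colon B\to\{\pm1\}$ and a class in $H^2(B;\Z_\epsilon)$, and an automorphism that fixes both lifts. There are finitely many characters. The group $H^2(B;\Z_\epsilon)$ is finitely generated, and it has rank at most one by transfer to a free or surface subgroup of finite index. So it has finitely many automorphisms, and the claim follows.

Lemma \ref{lem:cosets} gives generators of $A_1$ and representatives $\alpha_i$ of its left cosets. Some element of $\mathcal I(B,B')$ lifts to an isomorphism $G\to G'$ if and only if some $\psi_0\alpha_i$ does, and this is decidable. The group $\tilde A$ of all lifts of elements of $A_1$ is generated by lifts of the generators of $A_1$, the generators from Lemma \ref{lem:lift}(i), and one lift of the identity that inverts $Z$, if there is one.

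\textbf{Step 3: Admissibility.}
The group $\tilde A$ acts on the finite set $\op{Hom}(G,(\Z/2)^2)$. So its admissible elements form a subgroup $A$ of finite index with decidable membership. As in Step 2, we compute generators of $A$, and either find an admissible lift $\phi_0\colon G\to G'$ of an element of $\mathcal I(B,B')$ or learn that there is none.

Each $G_e$ contains $Z$, so these lifts take $G_e$ to a conjugate of $G_{e'}$. Since boundary planes are determined by their stabilizers, the local isomorphisms inducing $e\mapsto e'$ are exactly the elements of $\phi_0A$.

\textbf{Step 4: Boundary values.}
We may assume that the prescribed isomorphisms take $Z$ to $Z'$, as otherwise the answer is no. Let $\Omega_e\le\op{Out}(G_e)$ be the subgroup preserving $Z$. After composing with $\phi_0^{-1}$, we must decide whether a given element lies in the image of the computable homomorphism
\[
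A\longrightarrow\Omega:=\op{Sym}(\beta_v)\times\prod_e\Omega_e .
\]
If $\Sigma_e$ is a Klein bottle, an annulus or a M\"obius band, then $G_e$ is the plane crystallographic group $pg$, $pm$ or $cm$, and $\op{Out}(G_e)$ is finite. If $\Sigma_e$ is a torus, then $\Omega_e$ is the upper triangular subgroup of $\op{GL}_2(\Z)$, in a basis beginning with the fiber. So the unipotent matrices form a normal subgroup $\Z^k$ of finite index in $\Omega$. Apply Lemma \ref{lem:cosets} to its preimage in $A$. The question becomes a finite number of membership tests in an explicit subgroup of $\Z^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compute}]
By Lemmas \ref{lem:simple} and \ref{lem:sol}, together with (A1) and (A2), we can tell which of the following cases each manifold belongs to. If they belong to different cases, then $\BB(M,M')=\emptyset$.

\textbf{Case 1. Exceptional manifolds.}
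Closed orientable manifolds are compared by (A1). For $P^2\times I$ both bijections occur. A closed non-orientable Sol manifold is $P^2$-irreducible and has positive first Betti number, so it is sufficiently large. By \cite{Hei69}, two such manifolds are homeomorphic if and only if their fundamental groups are isomorphic, and (A5) applies.

\textbf{Case 2. $N$ is Euclidean.}
By (G1), $E$ is a three-dimensional crystallographic group. There are finitely many of these, and finitely many $\omega$ on each. By Theorem \ref{thm:complete}(i), only finitely many manifolds $M$ occur. The algorithm stores a table of them and of their sets $\BB(M,M)$, and finds by search a homeomorphism from each input to an entry of the table.

\textbf{Case 3. All other manifolds.}
Construct the two fundamental graphs. There are finitely many bijections $b$ and type-preserving isomorphisms $\Lambda\to\Lambda'$, so we fix one of each. By Theorem \ref{thm:complete}(ii), it suffices to decide whether there are local isomorphisms forming an equivalence compatible with $b$. Conjugating a local isomorphism by an element of $G_{v'}$ changes neither its effect on the edge groups nor its effect on $\beta_v$.

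\emph{Hyperbolic vertices.} By (A3), list the isomorphisms $G_v\cap\pi\to G_{v'}\cap\pi'$ up to conjugation. These groups have trivial center, so each isomorphism has at most one admissible extension to $G_v$. It has one exactly when $\omega(G_v)=\omega(G_{v'})$ and it intertwines the two outer actions of this finite group. We can test this, since any given isomorphism can be matched by search with its unique representative in the list. So we can list all local isomorphisms at $v$, up to conjugation.

\emph{Thin vertices.} Let $w$ be thin, and let $L\cong\Z^2$ be the stabilizer in $\pi$ of its boundary planes. We claim that the restriction to $L$ of an equivalence belongs to a computable finite set. If $w$ has a hyperbolic neighbor, this follows from the list just made, because $G_{w'}$ acts on $L'$ through a finite group.

Otherwise both boundary planes of $X_w$ are adjacent to Seifert pieces, with fibers $z_1,z_2\in L$. These are linearly independent. For a product piece, this is the minimality of the JSJ decomposition. For a twisted $I$-bundle, $\pm z_2$ is the image of $z_1$ under the covering involution of $L$. The eigenlines of that involution are the fiber slopes of the two Seifert fibrations of the $I$-bundle, and by minimality $z_1$ lies in neither. An equivalence takes $\{\pm z_1,\pm z_2\}$ to $\{\pm z_1',\pm z_2'\}$, which proves the claim.

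Lemma \ref{lem:lift}(ii) now gives a finite list that contains, up to conjugation, every local isomorphism at $w$ occurring in an equivalence.

\emph{Seifert vertices.} Run through all choices from these finite lists, keeping those that induce the given map on edges, agree along common edges, and lie over $b$. Every neighbor of a Seifert vertex $v$ is thin, so such a choice prescribes the isomorphisms of all edge groups at $v$. There are finitely many bijections $\beta_v\to\beta_{v'}$ over $b$. Proposition \ref{prop:seifert} therefore decides, for each Seifert vertex separately, whether the choice extends to it.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $M,M'$ are connected, and that the decompositions of Lemma \ref{lem:find} have been found.

\textbf{Case 1. Irreducible, $\partial$-irreducible manifolds.}
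We compute $\BB(M,M')$. This is immediate if one of the manifolds is $B^3$, $P^2\times I$ or $P^2\times S^1$. Otherwise, by Proposition \ref{prop:planes}, every homeomorphism is isotopic to one taking $\PP$ to $\PP'$. Conversely, take a homeomorphism between the cut manifolds that sends the two copies of each plane of $\PP$ to the two copies of a plane of $\PP'$, and $\partial M$ to $\partial M'$. It can be isotoped so as to descend to $M\to M'$, because $P^2$ has trivial mapping class group. These conditions concern only the boundary data of the simple pieces. So Theorem \ref{thm:compute} yields $\BB(M,M')$.

\textbf{Case 2. Irreducible manifolds.}
Applying Case 1 to all pairs of components of the cores, we compute $\BB(M_\DD,M'_{\DD'})$. Proposition \ref{prop:disks} then yields $\BB(M,M')$. If $M,M'$ are oriented and have boundary, this set also shows whether there is an orientation-preserving homeomorphism. If they are oriented and closed, (A1) shows it.

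\textbf{Case 3. General manifolds.}
The sphere system expresses $M$ as a connected sum of irreducible manifolds $M_1,\dots,M_s$, from which we discard copies of $S^3$, and of $r$ sphere bundles over the circle. Here $r$ is the first Betti number of the dual graph. We use the Kneser--Milnor theorem \cite[Chapter 3]{Hem76}. Non-orientable manifolds are classified by $r$ and the unordered list of the unoriented $M_i$. Orientable manifolds are classified by $r$ and the unordered list of the oriented $M_i$, up to reversing all orientations at once. In both situations the lists can be compared by Case 2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
We first show that closed irreducible manifolds $M,M'$ with isomorphic infinite fundamental groups are homeomorphic. If the group is torsion-free, both manifolds are aspherical, and $H_3$ detects orientability. The claim is then a known consequence of geometrization in the orientable case (see \cite{AFW15}), and is Heil's theorem \cite{Hei69} in the non-orientable case.

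If the group has torsion, neither manifold is aspherical, so both contain two-sided projective planes. Suppose $M\neq P^2\times S^1$, and let $\pi_1(M)$ act on the tree dual to the system of Proposition \ref{prop:planes}. The edge stabilizers have order two. The vertex stabilizers are the groups $E$ of the pieces, which are one-ended. They are therefore the maximal finitely generated one-ended subgroups. In particular $M'\neq P^2\times S^1$.

The edges at a vertex correspond to the centers in $X$, and so, by Smith's theorem, to the involutions of $E$. Hence each involution of $\pi_1(M)$ fixes exactly one edge, and two distinct vertices are adjacent exactly when their stabilizers meet non-trivially. An isomorphism $\pi_1(M)\to\pi_1(M')$ thus induces an equivariant isomorphism of trees. Its restrictions $E\to E'$ are admissible, since here $\omega$ is the action of $E$ on $H^3(E;\Z E)=H^3_c(X;\Z)$. By Theorem \ref{thm:complete}(i) they are induced by homeomorphisms of the pieces. These match the boundary planes as the isomorphism matches the involutions, so they glue to a homeomorphism $M\to M'$.

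Now, given two presentations, find by search closed manifolds with these fundamental groups, and decompose them as in Case 3 above. Each group is the free product of a free group of rank $r$ and the groups $\pi_1(M_i)$. The latter are neither trivial nor infinite cyclic, and they are freely indecomposable by Kneser's conjecture \cite[Theorem 7.1]{Hem76}. By the uniqueness of free product decompositions, it suffices to compare $r$ and the factors. The finite factors are recognized by (A2) and compared directly. The infinite ones are compared by the first part of the proof and Theorem \ref{thm:main}.
\end{proof}

\section{Computation and examples}\label{sec:examples}

The two examples show why both kinds of boundary data are needed.

\subsection{Example 1}
Let $K$ be the quotient of $T^3=\R^3/\Z^3$ by $-1$, with open neighborhoods of the eight singular points removed. It is simple, with $N=T^3$ and $E=\Z^3\rtimes\{\pm1\}$, and $\beta(K)=\frac12\Z^3/\Z^3\cong\mathbb F_2^3$. The automorphisms of $E$ are induced by the affine maps with linear part in $\op{GL}_3(\Z)$ and translation part in $\frac12\Z^3$. Hence $\BB(K,K)$ is the affine group $\op{AGL}_3(\mathbb F_2)$.

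There are $105$ ways to glue the eight boundary planes in pairs. Each gives a closed irreducible manifold with the single simple piece $K$, the same dual graph, and the orientation cover $T^3\,\#\,4(S^1\times S^2)$. By Case 1 of Section \ref{sec:proof}, the homeomorphism types correspond to the orbits of $\op{AGL}_3(\mathbb F_2)$ on the pairings. The four difference vectors of a pairing sum to zero, which leaves the patterns in Table \ref{tab:pairings}.

\begin{table}[ht]
\caption{Pairings of the boundary components of $K$.}\label{tab:pairings}
\begin{tabular}{c|c}
Difference vectors & Number of pairings\\ \hline
$a,a,a,a$ & $7\cdot1$\\
$a,a,b,b$ & $21\cdot2$\\
$a,b,c,a+b+c$ & $7\cdot8$
\end{tabular}
\end{table}

In each row, the first factor counts the multisets of differences, on which $\op{GL}_3(\mathbb F_2)$ is transitive. The second counts the pairings with given differences, on which the translations are transitive. So exactly three manifolds arise.

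\subsection{Example 2}
Let $J$ be the oriented exterior of a trefoil, which has no orientation-reversing self-homeomorphism, and let $\bar J$ be its mirror image. Let $R$ be the quotient of $T^2\times[-1,1]$ by $-1$, with open neighborhoods of the four singular points removed. It is simple and non-orientable. Orient its boundary torus, and form the boundary connected sums
\[
J\,\natural\,J\,\natural\,R\qquad\text{and}\qquad J\,\natural\,\bar J\,\natural\,R
\]
along the three tori, respecting their orientations. Each has an orientable boundary component of genus three. By Proposition \ref{prop:disks}, a homeomorphism between them would preserve the orientations of both trefoil exteriors or reverse both, so none exists. On the other hand, the two manifolds become homeomorphic once a non-orientable $1$-handle is attached to that component, again by Proposition \ref{prop:disks}.

\end{document}
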